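\documentclass[a4paper,11pt,fleqn]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\allowdisplaybreaks
\newcommand{\p}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\e}{\mathrm e}
\newcommand{\A}{\mathrm A}
\newcommand{\B}{\mathrm B}
\newcommand{\R}{\mathbb R}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dd}{\,\mathrm d}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
{\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}}

\begin{document}

\par\noindent{\LARGE\bf Inviscid limit of the isothermal\\ Navier--Stokes equations with large data\par}

\vspace{7mm}\par\noindent\hspace*{10mm}\parbox{140mm}{\small
We prove that solutions of the one-dimensional isothermal Navier--Stokes equations with constant viscosity
converge strongly, along a subsequence, to an entropy solution of the isothermal Euler equations as the viscosity vanishes.
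The data can be arbitrarily large, and the limit can contain shock waves and vacuum.
Both the periodic problem and the Cauchy problem with different end states are treated.
This is the case $\gamma=1$, which the theorem of Chen and Perepelitsa for polytropic gases leaves out.
We use the exponential solutions of the telegraph equation that parameterizes the conservation laws of the inviscid system.
The associated densities are corrected by terms with first and second derivatives
so that they are dissipated by the physical viscosity.
The Young measure is then reduced by means of Loewner's theorem on operator monotone functions.
The result extends to the viscous no-slip drift flux model.
}\par\vspace{3mm}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

The motion of a gas is described by the Navier--Stokes equations or, if internal friction is neglected, by the Euler equations.
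It is a classical question whether solutions of the first system converge to solutions of the second one when the viscosity tends to zero.
The question becomes hard once shock waves appear.
For barotropic flows in one space dimension, the viscous system reads
\[
\rho_t+(\rho u)_x=0,\qquad (\rho u)_t+\big(\rho u^2+p(\rho)\big)_x=\ve u_{xx},
\]
where $\rho$ is the density, $u$ is the velocity, $p$ is the pressure and $\ve>0$ is the viscosity.

The viscosity enters only one of the equations.
Hence the invariant regions behind the convergence proofs for artificial viscosity~\cite{DiPerna,LPS} are not available,
and for a long time convergence was known only for special flows such as a single shock wave~\cite{Gilbarg,HoffLiu}.
Chen and Perepelitsa~\cite{CP} proved convergence for large data when $p=\rho^\gamma$ with $\gamma>1$.
Schrecker and Schulz~\cite{SS1,SS2} covered pressure laws that are linear, or asymptotically linear, at high densities,
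but they still need the behavior $p\sim\rho^\gamma$ with $\gamma>1$ near vacuum.
For limits with small total variation, see~\cite{CKV}.

In the present paper we deal with the isothermal law $p=\rho$, that is, with the system
\begin{gather}\label{NS}
\rho_t+(\rho u)_x=0,\qquad (\rho u)_t+(\rho u^2+\rho)_x=\ve u_{xx}.
\end{gather}
Its inviscid counterpart, where $\ve=0$, is denoted by~$\mathcal E$.
Global solutions of~$\mathcal E$ were constructed by Nishida~\cite{Nishida} for data of bounded variation.
For data with $\rho\e^{|u|}\in L^\infty$, they were obtained by Huang and Wang~\cite{HW} and by LeFloch and Shelukhin~\cite{LS}
using artificial viscosities.
For the physical viscosity, the stability of a shock wave in the inviscid limit was proved in~\cite{EEK}.
To the best of our knowledge, convergence for general large data has remained open.
The method of~\cite{CP} cannot give it: when $\gamma=1$, the known viscous estimates
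yield no entropies with controlled production beyond mass, momentum and energy (Proposition~\ref{pro:Liouville}).

Our goal is to prove this convergence (Theorem~\ref{thm:Main}).
The theorem applies to any fixed smooth data with positive density that are periodic or constant near $\pm\infty$.
It also applies to suitable regularizations of all such data with $\rho\e^{\kappa|u|}\in L^s_\loc$ for some $\kappa>0$ and $s>1$.
No smallness is assumed and the time interval is arbitrary.

We follow the scheme that Opanasenko, Bihlo, Popovych and Sergyeyev~\cite{OBPS} applied to a no-slip drift flux model.
They single out~$\mathcal E$ as the essential subsystem of the model and linearize it to the telegraph equation,
whose solutions parameterize the hydrodynamic conservation laws.
The remaining equation is handled afterwards with the commuting operators
\begin{gather}\label{AB}
\A=\rho^{-1}\p_x,\qquad \B=\p_t+u\p_x.
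\end{gather}
These operators still commute on solutions of~\eqref{NS}, and we use them to build viscous corrections to the conservation laws.

Several other ingredients are known.
The exponential entropies and the idea of continuing them analytically in their parameter are due to~\cite{HW}.
The effective velocity goes back to~\cite{Kanel}, see also~\cite{BD}.
One-sided bounds for the stress and for the derivative of the effective velocity appear in~\cite{CDNP} and~\cite{BH}, respectively.
The general framework is compensated compactness~\cite{Murat,Tartar}.
The new steps are the differential inequality of Theorem~\ref{thm:Pointwise} and the reduction argument of Theorem~\ref{thm:Reduction}.

The plan is the following.
Section~\ref{sec:CLs} describes the conservation laws that we use,
and Section~\ref{sec:Data} specifies the data and gives the one-sided bounds.
The corrected densities are constructed in Section~\ref{sec:Corrections}
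and are turned into uniform estimates in Section~\ref{sec:Estimates}.
Section~\ref{sec:Reduction} is devoted to Young measures.
We pass to the limit in Section~\ref{sec:Limit} and treat the drift flux model in Section~\ref{sec:DriftFlux}.
Section~\ref{sec:Conclusions} discusses the scope of the results.

\section{Hydrodynamic conservation laws}\label{sec:CLs}

Put $v=\ln\rho$ and $m=\rho u$.
The conserved currents of~$\mathcal E$ that depend on $(u,v)$ alone, also called entropy pairs, are
\[
(\eta,q)=(\Psi_v,\ u\Psi_v+\Psi_u),\qquad\mbox{where}\quad \Psi_{uu}=\Psi_{vv}-\Psi_v,
\]
see~\cite[Section~11]{OBPS}.
The function $\zeta=\eta/\rho$ satisfies the equation $\zeta_{uu}=\zeta_{vv}+\zeta_v$, and on solutions of~\eqref{NS} we have
\begin{gather}\label{Balance}
\eta_t+q_x=\ve\zeta_uu_{xx}=(\ve\zeta_uu_x)_x-\ve(\zeta_{uu}u_x^2+\zeta_{uv}u_xv_x).
\end{gather}
The standard estimates for~\eqref{NS} bound $\sqrt\ve\,u_x$ and $\sqrt\ve\,v_x$ in~$L^2$.
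Thus they control the last term in~\eqref{Balance} when $\zeta_{uu}$ and~$\zeta_{uv}$ are bounded.
The next assertion, which is not used below, shows why this is not enough.

\begin{proposition}\label{pro:Liouville}
If $\zeta_{uu}$ and~$\zeta_{uv}$ are bounded on~$\R^2$, then $\eta$ is a linear combination of $1$, $\rho$, $m$
and the energy $E=\frac12\rho u^2+\rho\ln\rho$.
\end{proposition}

\begin{proof}
The symbol of $\p_u^2-\p_v^2-\p_v$ has no real zeros other than the origin.
Hence the Fourier transform of a bounded solution is supported at the origin, and such a solution is constant.
Therefore $\zeta_u=c_1u+c_2v+c_3$, and the equation for~$\zeta_u$ gives $c_2=0$.
It follows that $\zeta=c_1(\frac12u^2+v)+c_3u+c_4+c_5\e^{-v}$.
\end{proof}

We work instead with the eigenfunctions of the shifts in~$u$ and~$v$.
For $\xi\in(-1,1)$ we set
\[
a=\frac1{1-\xi^2},\qquad k=a\xi,\qquad \sigma=a-1,\qquad\mbox{so that}\quad \sigma=k\xi,\quad k^2=a\sigma.
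\]
The solution $\Psi=\e^{ku+av}/a$ gives
\[
\zeta_\xi=\e^{ku+\sigma v},\qquad \eta_\xi=\rho\zeta_\xi=(\rho\e^{\xi u})^a,\qquad q_\xi=(u+\xi)\eta_\xi.
\]
For these pairs, the balance~\eqref{Balance} takes the form
\begin{gather}\label{BalanceXi}
\p_t\eta_\xi+\p_xq_\xi=\p_xV_\xi-\Pi_\xi,\qquad
V_\xi=\ve k\zeta_\xi u_x,\quad \Pi_\xi=\ve k\zeta_\xi u_x(ku_x+\sigma v_x).
\end{gather}
The production~$\Pi_\xi$ has no sign.
The main difficulty is to bound it in~$L^1$.

\section{Initial data and one-sided bounds}\label{sec:Data}

We consider two types of data $(\rho_0,u_0)$ on the line:

\smallskip\noindent
(P)\enspace the data are $1$-periodic;

\noindent
(C)\enspace the data equal constants $(\rho^\pm,u^\pm)$ with $\rho^\pm>0$ for $\pm x\geqslant L$.

\smallskip\noindent
It is classical that for smooth data of either type with $\rho_0>0$, the system~\eqref{NS} has a unique global smooth solution~\cite{AKM,Hoff,Kanel}.
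On each strip $[0,T]\times\R$, this solution is bounded with all its derivatives, and $\inf\rho>0$.
In case~(C) it tends to the end states, and its derivatives tend to zero, as $x\to\pm\infty$.
These bounds depend on~$\ve$.

We introduce the notation
\[
h=\ve\A v,\qquad U=u+h,\qquad \theta=1-\ve\A u,\qquad \Theta=1-\ve\A U,\qquad b=\theta-1.
\]
Here $U=u+\ve\rho_x/\rho^2$ is the effective velocity, and $\rho\theta=\rho-\ve u_x$ is the pressure minus the viscous stress.

\begin{definition}\label{def:Admissible}
Let $(\rho_0^\ve,u_0^\ve)$, $0<\ve\leqslant\ve_0\leqslant1$, be smooth data that are all of type~(P),
or all of type~(C) with the same $L$, $\rho^\pm$ and~$u^\pm$.
This family is called \emph{admissible} if
\begin{itemize}\itemsep=0ex
\item[(H1)] $\rho_0^\ve\geqslant\ve$, \ $\ve\p_xu_0^\ve\leqslant\rho_0^\ve$ \ and \ $\ve\p_xU_0^\ve\leqslant\rho_0^\ve$;
\item[(H2)] $\rho_0^\ve\e^{\kappa|u_0^\ve|}$ and $\rho_0^\ve\e^{\kappa|U_0^\ve|}$ are bounded in $L^s_\loc(\R)$ for some $\kappa>0$ and $s>1$;
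\item[(H3)] $(\rho_0^\ve,\rho_0^\ve u_0^\ve)$ converges in $L^1_\loc(\R)$ to a pair $(\rho_0,\rho_0u_0)$ as $\ve\to0$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:Data}
Fixed smooth data of type~{\rm(P)} or~{\rm(C)} with $\rho_0>0$ form an admissible family for small~$\ve_0$.
Any measurable data of these types with $\rho_0\geqslant0$ and $\rho_0\e^{\kappa|u_0|}\in L^s_\loc(\R)$, where $\kappa>0$ and $s>1$,
are the limit of an admissible family.
\end{lemma}

\begin{proof}
For fixed smooth data and small~$\ve$, (H1) holds and $|U_0^\ve-u_0|\leqslant1$. This gives the first claim.

For the second one, take standard mollifiers~$\omega_j$ and put $\rho^j=\rho_0*\omega_j+\chi/j$ and $m^j=(\rho_0u_0)*\omega_j$.
Here $\chi=1$ in case~(P). In case~(C), $\chi$ is a nonnegative test function that is positive on $[-L-1,L+1]$, and we enlarge~$L$.
The function $(\rho,m)\mapsto\rho\e^{\kappa|m|/\rho}$ is convex and homogeneous of degree one.
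Hence $\rho^j\e^{\kappa|m^j|/\rho^j}\leqslant(\rho_0\e^{\kappa|u_0|})*\omega_j+\chi/j$.
It remains to let $j=j(\ve)$ tend to infinity so slowly that (H1) and the bound $|U_0^\ve-u_0^\ve|\leqslant1$ hold.
\end{proof}

From now on $(\rho,u)=(\rho^\ve,u^\ve)$ is the solution of~\eqref{NS} with data from an admissible family.
By the continuity equation, the operators~\eqref{AB} commute, and for any functions $F$ and~$J$,
\begin{gather}\label{Euler}
\rho(\B F+\A J)=\p_t(\rho F)+\p_x(\rho uF+J).
\end{gather}
The system~\eqref{NS} is equivalent to the first two of the equations
\begin{gather}\label{Beqs}
\ve\B v=\rho b,\qquad \B u=-\A(\rho\theta),\qquad \ve\B U=-\rho h,\qquad \ve\B\Theta=\rho(h^2+\theta-\Theta).
\end{gather}
The third equation follows from $\B h=\A(\rho b)$.
The fourth one follows from $\B\Theta=\A(\rho h)$ and the identity $\ve\A h=\theta-\Theta$.

\begin{lemma}\label{lem:OneSided}
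For all $t\geqslant0$ we have $\theta\geqslant0$, $\Theta\geqslant0$ and $\ve\leqslant(1+t)\rho$.
\end{lemma}

\begin{proof}
At $t=0$ this is~(H1).
Since $\B\theta=\ve\A^2(\rho\theta)$, the function $P=\rho\theta$ solves the linear parabolic equation $\B P=\ve(P_x/\rho)_x-u_xP$.
The maximum principle gives $\theta\geqslant0$.
Then $\ve\B\Theta\geqslant-\rho\Theta$ by~\eqref{Beqs}, and thus $\Theta\geqslant0$.
Finally, $\B(\ve/\rho)=1-\theta\leqslant1$.
\end{proof}

\section{Dissipative corrections of conservation laws}\label{sec:Corrections}

In this section we fix $\xi$ with $0<|\xi|\leqslant1/20$, so that $0<\sigma<2^{-8}$. We write $\zeta=\zeta_\xi$ and
\[
z=kh,\qquad d=\sigma(1-\Theta).
\]
Lemma~\ref{lem:OneSided} implies $b\geqslant-1$ and $d\leqslant\sigma$.

A natural candidate for a dissipated density is a combination of $\zeta$ and $\zeta\e^z$,
the latter being $\zeta$ with $u$ replaced by~$U$.
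This does not work where both $z$ and the compression~$b$ are large, as happens inside strong shock layers.
We therefore slow down the growth in~$z$ and add the term $\zeta\e^{z+d}$, whose material derivative does not involve~$b$.

Define the $C^{1,1}_\loc$ function~$G$ and the function $H=G-G'$ by
\[
\begin{array}{lll}
G(z)=\e+\e^z,\quad & H(z)=\e\quad & \mbox{for}\ z\leqslant1,\\[.5ex]
G(z)=2W,\quad & H(z)=W\quad & \mbox{for}\ z>1,\qquad\mbox{where}\quad W=\e^{(z+1)/2},
\end{array}
\]
and put
\[
F=F_\xi=\zeta\Big(G(z)+\frac18\e^{z+d}\Big),\qquad
J=\rho\zeta\Big(kH(z)\theta+\xi(1-\e\sigma)+\frac\xi8G'(z)\Big).
\]
Since $\max(1,\e^{z/2})\leqslant G\leqslant\e+\e^z$, we have
\begin{gather}\label{Fbounds}
\max\big(\eta_\xi(\rho,u),\,\eta_\xi(\rho,u+\tfrac12h)\big)\leqslant\rho F\leqslant3\big(\eta_\xi(\rho,u)+\eta_\xi(\rho,U)\big).
\end{gather}

\begin{theorem}\label{thm:Pointwise}
Almost everywhere,
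\begin{gather}\label{Pointwise}
\p_t(\rho F)+\p_x(\rho uF+J)\leqslant-\frac\sigma{16}\,\ve\zeta\big(u_x^2+|ku_xv_x|\big).
\end{gather}
\end{theorem}

\begin{proof}
The definitions and the relations between $a$, $k$, $\sigma$ and~$\xi$ give
\begin{gather*}
\ve\A\zeta=\zeta(\xi z-kb),\qquad \ve\xi\A(\rho\zeta)=\rho\zeta(z-\sigma b),\\
\ve\A z=k(\theta-\Theta),\qquad \sigma(\theta-\Theta)=\sigma b+d.
\end{gather*}
Using $z=k(U-u)$, $\zeta\e^{z+d}=\e^{kU+\sigma v+d}$ and~\eqref{Beqs}, we find
\begin{gather*}
\B(\zeta G)=-k\zeta H\A(\rho\theta)+\ve^{-1}\rho\zeta(\sigma Gb-G'z),\\
\B(\zeta\e^{z+d})=-\ve^{-1}\rho\zeta\e^{z+d}(z+d+z^2/a).
\end{gather*}
We combine the first expression with the first two terms of~$J$, and the second expression with the last term of~$J$.
The result is $\B F+\A J=\ve^{-1}\rho\zeta R$ with $R=R_1+\frac18R_2$, where
\begin{gather*}
R_1=-k^2Hb^2+k^2H'\theta(\theta-\Theta)+\sigma Hbz-N(z-\sigma b),\qquad N=G'-1-\sigma(H-\e),\\
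R_2=-\e^{z+d}(z+d+z^2/a)+G'z+G''d-\sigma H'b.
\end{gather*}
On the set $\{z=1\}$ we have $\A z=0$ almost everywhere, so there $G''$ and~$H'$ can be given their left-hand values.
In view of~\eqref{Euler} and the equalities $\rho b=-\ve u_x$ and $\rho z=\ve kv_x$, it suffices to prove that
\begin{gather}\label{Algebraic}
R\leqslant-\frac\sigma{16}\big(b^2+|bz|\big).
\end{gather}
Recall that $k^2\geqslant\sigma$. The proof splits into two cases.

\medskip\noindent\textbf{I.} $\boldsymbol{z\leqslant1.}$
Here $H'=0$, $G'=G''=\e^z$ and $N=\e^z-1$. First, we show that $R_2\leqslant0$. We have
\[
-\e^{-z-d}R_2=(1-\e^{-d})(z+d)+z^2/a.
\]
If $d\leqslant-1$, then both factors of the first summand are nonpositive.
If $d>-1$, then $1-\e^{-d}=\lambda d$ with $0<\lambda<2$, and the form $\lambda d^2+\lambda dz+z^2/a$ is nonnegative because $a\lambda<4$.

Next,
\[
R_1=-\e k^2b^2+\sigma(\e z+N)b-Nz,
\]
where $N$ has the sign of~$z$, $|N|\leqslant2|z|$ and $Nz\geqslant\frac12\min(z^2,|z|)$.
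Put $Z=\sigma(\e z+N)b+\sigma|bz|$, so that $Z\leqslant6\sigma|bz|$.
\begin{itemize}\itemsep=0ex
\item If $|z|\leqslant1$, then $Z\leqslant\sigma b^2+9\sigma z^2\leqslant\sigma b^2+Nz$.
\item If $z<-1$ and $b\geqslant0$, then $Z\leqslant0$.
\item If $z<-1$ and $b<0$, then $|b|\leqslant1$, and hence $Z\leqslant6\sigma|z|\leqslant Nz$.
\end{itemize}
In each subcase $R_1\leqslant-\sigma(b^2+|bz|)$, which implies~\eqref{Algebraic}.

\medskip\noindent\textbf{II.} $\boldsymbol{z>1.}$
Here $G'=H=W$, $G''=H'=W/2$ and $W/2\leqslant N\leqslant W$. Therefore,
\[
\frac RW\leqslant-k^2\Big(b^2-\frac{\theta^2}2\Big)+\frac{17}{16}\sigma|b|-\frac38z+Y,\qquad
Y=-\frac\sigma2\theta\Theta+\sigma bz+\frac S8,
\]
where $S=-\e^{(z-1)/2+d}(z+d+z^2/a)+d/2$.
We use the inequalities $b^2-\frac12\theta^2\geqslant\frac14b^2-\frac32$ and $\frac{17}{16}|b|\leqslant\frac18b^2+3$ to obtain
\[
\frac RW\leqslant-\frac\sigma8b^2+5\sigma-\frac38z+Y\leqslant-\frac\sigma8b^2+Y.
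\]
As $W\geqslant1$, it remains to check that $Y\leqslant\frac\sigma{16}b^2-\sigma|bz|$.

A.\ Let $\Theta\geqslant4z$, and thus $d<0$.
If $z+d\geqslant0$, then clearly $S\leqslant0$.
If $z+d<0$, then the first term of~$S$ is at most $\e^{-(z+1)/2}|d|\leqslant|d|/\e$, and again $S\leqslant0$.
Since $\theta\geqslant0$, we get
\[
Y\leqslant\sigma z(b-2\theta)=-\sigma z(b+2)\leqslant-\sigma|bz|.
\]

B.\ Let $\Theta<4z$.
Then $d>-4\sigma z$, so that $z+d>0$ and $\e^{(z-1)/2+d}\geqslant\e^{-4\sigma}$.
Hence $S\leqslant-\e^{-4\sigma}z^2/a+\sigma/2\leqslant-z^2/2$. Since $\theta\Theta\geqslant0$ and $\sigma<2^{-8}$,
\[
Y+\sigma|bz|\leqslant2\sigma|bz|-\frac{z^2}{16}\leqslant\frac\sigma{16}b^2+16\sigma z^2-\frac{z^2}{16}\leqslant\frac\sigma{16}b^2.\qedhere
\]
\end{proof}

\section{Uniform estimates}\label{sec:Estimates}

We choose $\xi_0>0$ with $\xi_0\leqslant\min(\kappa,1/20)$ and $a_0:=a(\xi_0)\leqslant s$, and we put $\Lambda=\rho\e^{\xi_0|u|}$.
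Below $Q=(0,T)\times(-M,M)$ is an arbitrary rectangle.
Constants~$C$ may depend on $Q$, on~$\xi$ and on the family of data, but not on~$\ve$.

\begin{proposition}\label{pro:Basic}
For $0<|\xi|\leqslant\xi_0$,
\[
\sup_{0\leqslant t\leqslant T}\int_{-M}^M\Lambda^{a_0}\dd x+\ve\iint_Q\zeta_\xi\big(u_x^2+|u_xv_x|\big)\dd x\dd t\leqslant C.
\]
\end{proposition}

\begin{proof}
We have $\eta_\xi\leqslant1+(\rho\e^{\kappa|u|})^s$. By~\eqref{Fbounds} and~(H2), $\rho F_\xi$ is bounded in $L^1_\loc$ at $t=0$.
Moreover, $\Lambda^{a_0}\leqslant\rho(F_{\xi_0}+F_{-\xi_0})$.
In case~(P), it is therefore enough to integrate~\eqref{Pointwise} over a period.

In case~(C) we may assume that $M\geqslant L$.
As a function of $(1/\rho,u,h,d)$, the density~$F$ is convex.
Indeed, $G'/G$ is nondecreasing, so both summands of~$F$ have convex logarithms.
The tangent affine function of~$F$ at the point $(1/\rho^\pm,u^\pm,0,0)$, multiplied by~$\rho$, has the form
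\[
\mathcal L=\ell_0+\ell_1\rho+\ell_2m+\ve\ell_3v_x+\ve\ell_4U_x,\qquad \ell_4>0.
\]
We replace the coefficients by smooth functions of~$x$ that take these values for $\pm x\geqslant M$, keeping $\ell_4>0$.
Then $\rho F-\mathcal L\geqslant0$ for $|x|\geqslant M$, with equality at $t=0$. Put
\[
X(t)=\int_{-M}^M(1+\rho+\rho u^2+\rho|h|)\dd x,\qquad\mbox{so that}\quad X(0)\leqslant C.
\]
The relations $\ve v_x=\rho h$ and $\ve U_x\leqslant\rho$ give $\int_{-M}^M\mathcal L\dd x\leqslant CX(t)$.
At $t=0$ we have $|\int_{-M}^M\mathcal L\dd x|\leqslant C$, as one sees by integrating the last term by parts and using~(H1).

We subtract $\p_t\mathcal L$ from both sides of~\eqref{Pointwise}, integrate over $(0,t)\times(-M',M')$ and let $M'\to\infty$.
The lateral boundary terms tend to constant multiples of~$t$ determined by the end states.
After integration by parts, the rest of the contribution of $\p_t\mathcal L$ is
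\[
\int_0^t\!\!\int\big(\ell_1'm+\ell_2'(\rho u^2+\rho)+\ve\ell_2''u\big)\dd x\dd t'-\ve\int(\ell_3'v+\ell_4'U)\dd x\,\Big|_0^t.
\]
By Lemma~\ref{lem:OneSided}, $\ve\leqslant C\rho$, which also gives $\ve|v|\leqslant C(1+\rho)$. Consequently,
\begin{gather}\label{Gronwall}
\int_{-M}^M\rho F_\xi\dd x+\frac{\sigma\ve}{16}\int_0^t\!\!\int_{-M}^M\zeta_\xi\big(u_x^2+|ku_xv_x|\big)\dd x\dd t'
\leqslant C\Big(1+X(t)+\int_0^tX\dd t'\Big).
\end{gather}
We have $\rho(1+u^2+|h|)\leqslant C\rho(\e^{\xi_0|u|}+\e^{\xi_0|u+h/2|})$ and $a_0>1$. Hence~\eqref{Fbounds} yields, for every $\delta>0$,
\[
X\leqslant\delta\int_{-M}^M\rho(F_{\xi_0}+F_{-\xi_0})\dd x+C_\delta.
\]
We add the inequalities~\eqref{Gronwall} for $\xi=\pm\xi_0$, take $\delta$ small and apply Gronwall's lemma.
This bounds~$X$ on $[0,T]$, and then~\eqref{Gronwall} proves the claim for each~$\xi$.
\end{proof}

\begin{lemma}\label{lem:Terms}
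For $|\xi|\leqslant\xi_0/2$, the functions $\eta_\xi$, $q_\xi$ and~$\Pi_\xi$ are bounded in $L^1(Q)$,
and $\|V_\xi\|_{L^{4/3}(Q)}\leqslant C\ve^{1/4}$.
\end{lemma}

\begin{proof}
The first claim follows from Proposition~\ref{pro:Basic} and the bound $(1+|u|)\eta_\xi\leqslant C\Lambda^a$.
Further, $a|\xi|\leqslant\xi_0(a-\frac12)$ and $2a-1\leqslant a_0$. By Lemma~\ref{lem:OneSided},
\[
\ve\zeta_\xi=\frac\ve\rho\,\eta_\xi\leqslant C\sqrt\ve\,\rho^{-1/2}\eta_\xi\leqslant C\sqrt\ve\,\Lambda^{a-1/2}.
\]
Thus $\|\sqrt{\ve\zeta_\xi}\|_{L^4(Q)}\leqslant C\ve^{1/4}$.
Since $k\sqrt{\ve\zeta_\xi}\,u_x$ is bounded in $L^2(Q)$, H\"older's inequality completes the proof.
\end{proof}

The next estimate is an interaction estimate for the mass and~$\eta_\xi$, similar to the pressure estimate in~\cite{CP}.

\begin{lemma}\label{lem:Higher}
There are $r>2$ and $\kappa_1\in(0,\xi_0)$, independent of~$Q$, such that $\Lambda_1:=\rho\e^{\kappa_1|u|}$ is bounded in $L^r(Q)$.
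\end{lemma}

\begin{proof}
Let $\xi=\pm\xi_0/2$, and let $\omega(x)$ be a test function that equals~$1$ on $[-M,M]$.
By Proposition~\ref{pro:Basic}, applied to a larger rectangle, the function $\psi=\omega\int_{-\infty}^x\omega\rho\dd x'$ is bounded, and
\[
\psi_x=\omega^2\rho+O(1),\qquad \psi_t=-\omega^2m+O(1),
\]
where the remainders vanish outside $\mathop{\rm supp}\omega$.
We multiply~\eqref{BalanceXi} by~$\psi$ and integrate over $(0,T)\times\R$.
The identity $\rho q_\xi-m\eta_\xi=\xi\rho\eta_\xi$, Proposition~\ref{pro:Basic} and Lemma~\ref{lem:Terms} give
\[
|\xi|\iint\omega^2\rho\eta_\xi\leqslant C+\iint\omega^2\rho|V_\xi|\leqslant C+C\Big(\iint\omega^2\rho\eta_\xi\Big)^{1/2},
\]
where we have used $\rho|V_\xi|=\sqrt{\ve\rho\eta_\xi}\,\sqrt{\ve\zeta_\xi}\,|ku_x|$.
Hence $\rho\eta_{\pm\xi_0/2}$ are bounded in $L^1(Q)$.
We take $r=1+a(\xi_0/2)$ and $\kappa_1=k(\xi_0/2)/r$.
\end{proof}

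We now fix $\xi_*\in(0,\kappa_1/2]$ with $2a(\xi_*)<r$ and put $I=(-\xi_*,\xi_*)$. Uniformly in $\xi\in I$,
\begin{gather}\label{Growth}
\eta_\xi+|q_\xi|\leqslant C\rho^{a/4}\Lambda_1^{3a/4}.
\end{gather}

\begin{corollary}\label{cor:Compact}
For $\xi\in I$, the functions $\eta_\xi$ and~$q_\xi$ are bounded in $L^{r/a}(Q)$, where $r/a>2$,
and the family $\p_t\eta_\xi+\p_xq_\xi$ is precompact in $H^{-1}_\loc(Q)$ as $\ve\to0$.
\end{corollary}

\begin{proof}
The first claim follows from~\eqref{Growth} and Lemma~\ref{lem:Higher}. It shows that the family is bounded in $W^{-1,r/a}(Q)$.
In two dimensions, $L^1(Q)$ is compactly embedded in $W^{-1,4/3}(Q)$.
By~\eqref{BalanceXi} and Lemma~\ref{lem:Terms}, the family is thus precompact in $W^{-1,4/3}(Q)$.
Interpolation gives the second claim.
\end{proof}

\section{Reduction of Young measures}\label{sec:Reduction}

The reduction arguments in~\cite{HW,LS} are carried out for bounded $\rho\e^{|u|}$.
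We have only a small exponential moment and an arbitrarily short interval of parameters~$\xi$.
The argument below relies on two classical theorems.

\medskip\noindent
\textbf{Loewner's theorem}~\cite[Theorem~V.3.4 and Corollary~V.4.5]{Bhatia}.
Let $\beta\in C^1(I)$ be real, and let the kernel $K(\xi,\xi')=(\beta(\xi')-\beta(\xi))/(\xi'-\xi)$, with $K(\xi,\xi)=\beta'(\xi)$, be positive semidefinite.
Then there is a finite positive measure~$\mu$ on $[-1/\xi_*,1/\xi_*]$ such that
$\beta(\xi)=\beta(0)+\int\xi(1-\lambda\xi)^{-1}\dd\mu(\lambda)$. Equivalently,
\begin{gather}\label{Loewner}
K(\xi,\xi')=\int\frac{\mathrm d\mu(\lambda)}{(1-\lambda\xi)(1-\lambda\xi')}.
\end{gather}

\noindent
\textbf{Nevanlinna's theorem}~\cite[Theorems~2.1 and~2.2]{Duren}.
Let $\mathcal N$ be the field of quotients of bounded holomorphic functions on the upper half-plane.
The nontangential boundary values of any nonzero $f\in\mathcal N$ satisfy $\ln|f|\in L^1_\loc(\R)$.

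\medskip

Note that $\mathcal N$ contains each holomorphic function~$f$ with $\mathop{\rm Im}f\geqslant0$, since $1/(f+\mathrm i)$ is bounded.
Let $\mathbb H=\{(\rho,u)\mid\rho>0\}$, and let angular brackets denote integration with respect to a measure~$\nu$ on~$\mathbb H$.

\begin{theorem}\label{thm:Reduction}
Let $\nu$ be a finite positive Borel measure on~$\mathbb H$ such that $\xi\mapsto\eta_\xi$ is a continuous map from $I$ to $L^2(\nu)$
and $q_\xi\in L^1(\nu)$ for $\xi\in I$. Suppose that for all $\xi,\xi'\in I$,
\begin{gather}\label{Commutation}
(\xi'-\xi)\langle\eta_\xi\eta_{\xi'}\rangle=\langle\eta_\xi\rangle\langle q_{\xi'}\rangle-\langle\eta_{\xi'}\rangle\langle q_\xi\rangle.
\end{gather}
Then either $\nu=0$ or $\nu$ is a unit Dirac mass.
\end{theorem}

\begin{proof}
Let $\nu\ne0$. Put $f_\xi=\eta_\xi/\langle\eta_\xi\rangle$ and $\beta(\xi)=\langle q_\xi\rangle/\langle\eta_\xi\rangle$.
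The relation~\eqref{Commutation} becomes
\[
\frac{\beta(\xi')-\beta(\xi)}{\xi'-\xi}=\langle f_\xi f_{\xi'}\rangle.
\]
The right-hand side is a continuous Gram kernel. Hence $\beta\in C^1(I)$, and Loewner's theorem applies.
By~\eqref{Loewner}, the correspondence $f_\xi\mapsto(1-\lambda\xi)^{-1}$ extends to an isometry
from the closed span of the functions~$f_\xi$ in $L^2(\nu)$ into $L^2(\mu)$.

Let $D\subset\mathbb H$ be a compact set with $\nu(D)>0$.
Project its indicator function to the above span and denote by~$g_D$ the image of this projection under the isometry.
Then for $\xi\in I$,
\[
\frac{\Phi_D(\xi)}{\langle\eta_\xi\rangle}=C_D(\xi),\qquad
\Phi_D(\xi):=\int_D\exp\frac{v+\xi u}{1-\xi^2}\dd\nu,\qquad
C_D(\xi):=\int\frac{g_D(\lambda)\dd\mu(\lambda)}{1-\lambda\xi}.
\]
The function~$\Phi_D$ is holomorphic on $\mathbb C\setminus\{-1,1\}$ and positive on $(-1,1)$.
The function~$C_D$ is holomorphic on $(\mathbb C\setminus\R)\cup I$ and positive on~$I$.
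Since $\xi/(1-\lambda\xi)$ has positive imaginary part on the upper half-plane,
$\xi C_D(\xi)$ is there the difference of two functions with nonnegative imaginary parts.

Let $D'$ be another compact set of positive measure.
The identity $\Phi_DC_{D'}=\Phi_{D'}C_D$ extends from~$I$ to the upper half-plane.
Therefore $\Phi_D/\Phi_{D'}$ is a nonzero element of~$\mathcal N$, and Nevanlinna's theorem gives
\begin{gather}\label{Log}
\int_{-1}^1\Big|\ln\frac{\Phi_D(\xi)}{\Phi_{D'}(\xi)}\Big|\dd\xi<\infty.
\end{gather}

Suppose that $v+u$ is not constant on the support of~$\nu$.
Then we can choose $D$ and~$D'$ with $\min_D(v+u)-\max_{D'}(v+u)=2c>0$. For $\xi<1$ close to~$1$, this implies
\[
\ln\frac{\Phi_D(\xi)}{\Phi_{D'}(\xi)}\geqslant\ln\frac{\nu(D)}{\nu(D')}+\frac c{1-\xi^2},
\]
which contradicts~\eqref{Log}.
The same argument near $\xi=-1$ shows that $v-u$ is constant on the support.
Thus $\nu$ is a point mass of some weight $w>0$, and~\eqref{Commutation} reduces to $w=w^2$.
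\end{proof}

\section{The inviscid limit}\label{sec:Limit}

We restore the superscript~$\ve$. For limit states, we set $u=0$ and $E=0$ where $\rho=0$.

\begin{theorem}\label{thm:Main}
Let $(\rho^\ve,u^\ve)$ solve~\eqref{NS} with data from an admissible family.
Every sequence $\ve\to0$ has a subsequence along which
\[
(\rho^\ve,\rho^\ve u^\ve)\to(\rho,\rho u)\quad\mbox{in}\quad L^2_\loc\big([0,\infty)\times\R\big).
\]
The limit is an entropy solution of~$\mathcal E$ with data $(\rho_0,u_0)$. That is, it satisfies
\[
\rho_t+(\rho u)_x=0,\qquad (\rho u)_t+(\rho u^2+\rho)_x=0,\qquad E_t+\big(u(E+\rho)\big)_x\leqslant0
\]
in the weak form with test functions on $[0,\infty)\times\R$ and with the initial values $\rho_0$, $\rho_0u_0$ and $E(\rho_0,u_0)$.
Moreover, $\rho\e^{\xi_0|u|}\in L^\infty_\loc\big([0,\infty);L^{a_0}_\loc(\R)\big)$.
\end{theorem}

\begin{proof}
Along a subsequence there is a Young measure~\cite{Ball}, that is, a measurable family of positive measures $\nu_{t,x}$ on~$\mathbb H$ of mass at most one such that
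\begin{gather}\label{Young}
g(\rho^\ve,u^\ve)\rightharpoonup\langle\nu_{t,x},g\rangle\quad\mbox{in}\quad L^1(Q)
\end{gather}
for all~$Q$ and all $g\in C_c(\mathbb H)$.
By Lemma~\ref{lem:Higher}, $\langle\nu_{t,x},\Lambda_1^r\rangle\in L^1(Q)$.
The same lemma extends~\eqref{Young} to each continuous~$g$ for which $g/(1+\Lambda_1^r)$ tends to zero outside compact subsets of~$\mathbb H$.
The sets $\{\rho\geqslant\delta,\ \Lambda_1\leqslant1/\delta\}$ are compact.
Hence this holds if $|g|$ is bounded by a finite sum of terms
\[
C\rho^\alpha\Lambda_1^{\alpha'}\qquad\mbox{with}\quad \alpha>0,\quad \alpha'\geqslant0,\quad \alpha+\alpha'<r.
\]
By~\eqref{Growth}, this class contains $\eta_\xi$, $q_\xi$ and $\eta_\xi\eta_{\xi'}$ for $\xi,\xi'\in I$.
It also contains $\rho$, $\rho^2$, $m$, $m^2$, $\rho u^2$, $E$ and $u(E+\rho)$.

Corollary~\ref{cor:Compact} allows us to apply the div--curl lemma~\cite{Murat,Tartar}.
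It states that the weak limit of $\eta_\xi q_{\xi'}-\eta_{\xi'}q_\xi=(\xi'-\xi)\eta_\xi\eta_{\xi'}$
is the same bilinear expression in the weak limits of the factors.
Thus, for almost every $(t,x)$, the measure~$\nu_{t,x}$ satisfies~\eqref{Commutation} for all rational $\xi,\xi'\in I$.
By~\eqref{Growth} and dominated convergence, $\eta_\xi$ and~$q_\xi$ depend continuously on~$\xi$ in $L^2(\nu_{t,x})$.
So \eqref{Commutation} holds for all $\xi,\xi'\in I$.

By Theorem~\ref{thm:Reduction}, $\nu_{t,x}$ is either a unit mass at a point $(\rho,u)(t,x)\in\mathbb H$ or zero.
In the latter case we put $\rho(t,x)=0$.
Then $g(\rho^\ve,u^\ve)\rightharpoonup g(\rho,u)$ for all the functions~$g$ listed above.
Applying this to $\rho$, $\rho^2$, $m$ and~$m^2$, we obtain the strong convergence in $L^2(Q)$.
The last claim of the theorem follows from Proposition~\ref{pro:Basic} and Fatou's lemma.

It remains to pass to the limit in~\eqref{NS} and in the energy balance
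\[
\p_tE+\p_x\big(u(E+\rho)\big)=\tfrac12\ve(u^2)_{xx}-\ve u_x^2\leqslant\tfrac12\ve(u^2)_{xx},
\]
which holds for the viscous solutions. For these solutions, Lemma~\ref{lem:OneSided} gives
\[
\ve(|u|+u^2)\leqslant C\sqrt{\ve\rho}\,(|u|+u^2)\leqslant C\sqrt{\ve\Lambda},
\]
and the right-hand side tends to zero in $L^1(Q)$. Hence the viscous terms disappear.
The initial densities and momenta converge by~(H3).
The initial energies converge in measure by (H2) and~(H3), also on the set $\{\rho_0=0\}$, since $\rho u^2\leqslant C(\rho\cdot\rho\e^{\kappa|u|})^{1/2}$.
They are locally equi-integrable by~(H2), and so they converge in $L^1_\loc$.
\end{proof}

Combining this theorem with Lemma~\ref{lem:Data}, we get an existence result for unbounded data.

\begin{corollary}
For any data of type~{\rm(P)} or~{\rm(C)} with $\rho_0\geqslant0$ and $\rho_0\e^{\kappa|u_0|}\in L^s_\loc(\R)$ for some $\kappa>0$ and $s>1$,
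the system~$\mathcal E$ has a global entropy solution that is a limit of solutions of~\eqref{NS}.
\end{corollary}

\section{The no-slip drift flux model}\label{sec:DriftFlux}

Adding viscosity to the model studied in~\cite{OBPS}, we obtain the system
\begin{gather}\label{DF}
\rho^i_t+(\rho^iu)_x=0,\quad i=1,2,\qquad (\rho u)_t+(\rho u^2+\rho)_x=\ve u_{xx},\qquad \rho=\rho^1+\rho^2.
\end{gather}
It is partially coupled: the pair $(\rho,u)$ solves~\eqref{NS}, and the mass fraction $c=\rho^1/\rho$ solves $\B c=0$.

\begin{theorem}
Let the initial partial densities $\rho_0^{i,\ve}$ be smooth, nonnegative and convergent in $L^1_\loc(\R)$.
Suppose that the total densities and the velocities form an admissible family with $\rho_0\not\equiv0$.
Along the subsequence from Theorem~\ref{thm:Main}, $\rho^{i,\ve}$ and $\rho^{i,\ve}u^\ve$ converge in $L^2_\loc([0,\infty)\times\R)$,
and the limit is a weak solution of~\eqref{DF} with $\ve=0$.
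\end{theorem}

\begin{proof}
The mass coordinates $y^\ve=\int_0^x\rho_0^\ve\dd x'-\int_0^tm^\ve\dd t'$ satisfy $\A y^\ve=1$ and $\B y^\ve=0$,
and they converge in $L^1_\loc$ by Theorem~\ref{thm:Main}.
Since $\B c^\ve=0$, the fraction~$c^\ve$ is a function of~$y^\ve$ alone. Hence, for any bounded continuous~$\phi$, the integral
\[
\Delta^\ve=\int_\R\e^{-|y^\ve|}\,\big|\rho^{1,\ve}-\rho^\ve\phi(y^\ve)\big|\dd x
\]
does not depend on~$t$.
Evaluating it at $t=0$, where its tails are uniformly small, we see that it converges to
$\int\e^{-|y_0|}|\rho^1_0-\rho_0\phi(y_0)|\dd x$ with $y_0=\int_0^x\rho_0\dd x'$.
The map~$y_0$ takes the measure $\rho_0\dd x$ to the Lebesgue measure and is injective outside a null set of $\rho_0\dd x$.
Therefore this limit can be made arbitrarily small by the choice of~$\phi$.

For fixed~$\phi$, the functions $\e^{-|y^\ve|}\rho^\ve\phi(y^\ve)$ converge in $L^1_\loc$.
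It follows that $\e^{-|y^\ve|}\rho^{1,\ve}$ is a Cauchy sequence in $L^1_\loc$, and so $\rho^{1,\ve}$ converges locally in measure.
Then $\rho^{1,\ve}u^\ve$ converges locally in measure on $\{\rho>0\}$, and on $\{\rho=0\}$ it tends to zero with~$m^\ve$.
The bounds $\rho^{1,\ve}\leqslant\rho^\ve$ and $|\rho^{1,\ve}u^\ve|\leqslant|m^\ve|$ give convergence in $L^2_\loc$,
which suffices for passing to the limit. The second phase is obtained by subtraction.
\end{proof}

\section{Conclusions}\label{sec:Conclusions}

We have established the inviscid limit for the one-dimensional isothermal Navier--Stokes equations with constant viscosity and large data,
and we have transferred it to the no-slip drift flux model.
The proof uses only a short arc of exponential solutions of the telegraph equation.
For small parameters, the associated conservation laws admit corrections that the physical viscosity dissipates.
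Loewner's theorem then carries the information from this arc to the points $\xi=\pm1$,
where the entropies separate the values of the Riemann invariants $u\pm v$.

Our hypotheses are stronger than those used in~\cite{CP} for $\gamma>1$.
We need a small exponential moment in place of finite energy, and the data are periodic or constant near infinity.
Rough data must also be regularized so that the one-sided bounds~(H1) hold.
Proposition~\ref{pro:Liouville} suggests that data having only finite energy require a different idea, and we leave this case open.
As in other results obtained by compensated compactness, we prove convergence along subsequences and do not claim that the limit is unique.

\end{document}
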